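\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\cA}{\mathcal A}

\begin{document}

\title[Rational curves on hyperk\"ahler varieties]{Rational curves on hyperk\"ahler varieties over finite fields}
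\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Bogomolov and Tschinkel on rational curves over finite fields for Lagrangian fibred hyperk\"ahler varieties of $K3^{[n]}$ type, $n\geq 2$, in large characteristic, and for those of the other known types when the Picard number is at least three. In particular, if a hyperk\"ahler variety of known type over a number field has dimension at least four and Picard number at least five, then modulo almost every prime each of its points lies on a rational curve.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A complex projective manifold with trivial canonical class is not uniruled, so its very general point lies on no rational curve. Over $\Fbar$ there are no very general points, and a countable union of proper subvarieties can contain every closed point. Bogomolov suggested in 1981 that the rational curves on a K3 surface might form such a union. Bogomolov and Tschinkel proved this for Kummer surfaces, and made the following conjecture in all dimensions.

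\begin{conjecture}[{\cite[\S 7 of the arXiv version]{BT05}}]\label{conj}
Let $X$ be a smooth projective variety over $\Fbar$ with trivial canonical class and trivial \'etale fundamental group. Then every closed point of $X$ lies on a rational curve.
\end{conjecture}

The higher dimensional cases treated in \cite{BT05} are resolutions of finite quotients, either of abelian threefolds or of products of an elliptic curve with a K3 surface for which the conjecture is known. Hilbert schemes of points on such a K3 surface give further cases. In this article we treat hyperk\"ahler varieties which need not be built from abelian varieties or Kummer surfaces.

\subsection{Hyperk\"ahler varieties}

A hyperk\"ahler manifold is of \emph{known type} if it is deformation equivalent to a Hilbert scheme of points on a K3 surface ($K3^{[n]}$ type), to a generalised Kummer variety, or to one of O'Grady's two examples. We write $q$ for the Beauville--Bogomolov form and $\rho$ for the Picard number. A projective hyperk\"ahler manifold of known type is birational to one with a Lagrangian fibration if and only if it has a non-zero divisor class $f$ with $q(f)=0$.

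\begin{definition}\label{def:admissible}
A complex projective hyperk\"ahler manifold $Y$ of known type and dimension $2n\geq 4$ is \emph{admissible} if
\begin{enumerate}
\item $\NS(Y)$ contains a non-zero isotropic class, and
\item $Y$ is of $K3^{[n]}$ type, or $\rho(Y)\geq 3$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
Let $B$ be a scheme of finite type over $\bZ$, and let $\mathcal X\to B$ be a smooth projective morphism whose fibres over $B(\bC)$ are admissible. Then there is $p_0$ such that for every prime $p>p_0$ and every $b\in B(\Fbar)$, every closed point of $\mathcal X_b$ lies on a rational curve.
\end{theorem}

The theorem concerns all members of the family and all of their points. The varieties $\mathcal X_b$ are often not uniruled, see Example \ref{ex:moduli}. By Meyer's theorem an indefinite lattice of rank at least five is isotropic, so we obtain:

\begin{corollary}\label{cor:five}
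Let $X$ be a hyperk\"ahler variety of known type over a number field, of dimension at least $4$ and geometric Picard number at least $5$. Then Conjecture \ref{conj} holds for the reductions of $X$ at all but finitely many primes.
\end{corollary}

Conjecture \ref{conj} remains open in general. Our argument needs an isotropic class and dimension at least four, and we give no bound for $p_0$, which depends on the family.

\subsection{Doubly fibred covers}

The arithmetic input is a theorem of Bogomolov--Tschinkel and Poonen \cite{BT05b,Poo}: the multiples of a generating subvariety of an abelian variety over $\Fbar$ contain every closed point. We apply it to the intersection of a uniruled divisor with a fibre of a Lagrangian fibration. This gives nothing when the intersection is a union of translates of abelian subvarieties, which may happen on special fibres, or even on all fibres (Example \ref{ex:cosets}). Both difficulties are removed by the following result over $\bC$.

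\begin{theorem}\label{cover}
Let $Y$ be admissible. There is a projective hyperk\"ahler manifold $Y'$ of the same deformation type, with a dominant rational map $Y'\dashrightarrow Y$ and two Lagrangian fibrations $\pi_1,\pi_2\colon Y'\to\bP^n$, such that:
\begin{enumerate}
\item\label{cover:finite} $(\pi_1,\pi_2)\colon Y'\to\bP^n\times\bP^n$ is finite.
\item\label{cover:divisor} There is a uniruled prime divisor on $Y'$ whose intersection with the geometric generic fibre of one of the $\pi_i$ has a component which is not a translate of an abelian subvariety.
\end{enumerate}
\end{theorem}

We construct $Y'$ from Shafarevich--Tate twists \cite{Mar14,AR}. Twists were used to produce rational curves on elliptic K3 surfaces in \cite{BT00}, and fibrewise multiplication was applied to rational points on Lagrangian fibrations in \cite{HT}. To prove (\ref{cover:divisor}) we play the two fibrations against the simple connectedness of $Y'$. This idea comes from the work of Corvaja and Zannier on the Hilbert property \cite{CZ}.

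\subsection{Structure of the paper}

Section \ref{sec:prelim} collects background material. In Section \ref{sec:criterion} we give a criterion for every point to lie on a rational curve, valid in any positive characteristic. We study twists in Section \ref{sec:twists}, and prove the two parts of Theorem \ref{cover} in Sections \ref{sec:second} and \ref{sec:divisors}. Theorem \ref{main} is deduced in Section \ref{sec:reduction}, and Section \ref{sec:examples} contains examples.

\section{Preliminaries}\label{sec:prelim}

Varieties are integral, and their points are closed unless stated otherwise. A rational curve may be singular. Throughout, $k=\Fbar$.

\subsection{Rational curves and dominant maps}

A projective variety over $k$ has \emph{property} (R) if each of its points lies on a rational curve. Uniruled varieties have property (R), because rational curves specialise to unions of rational curves.

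\begin{lemma}\label{transfer}
Let $\psi\colon X'\dashrightarrow X$ be a dominant, generically \'etale map of smooth projective $k$-varieties with trivial canonical bundles. If $X'$ has property \textup{(R)}, then so does $X$.
\end{lemma}

\begin{proof}
The pullback of a volume form on $X$ extends to a non-zero, and hence nowhere vanishing, top form on $X'$. So $\psi$ is \'etale wherever it is defined.

Let $\Gamma$ be the normalised graph of $\psi$, with projections $a\colon\Gamma\to X'$ and $b\colon\Gamma\to X$. Given $x\in X$, choose $\gamma\in b^{-1}(x)$. If $a$ is an isomorphism at $\gamma$, then $\psi$ takes a rational curve through $a(\gamma)$ to a rational curve through $x$. Otherwise $\gamma$ lies on an exceptional divisor of $a$, and such a divisor is ruled over its image by Abhyankar's theorem \cite[VI.1.2, VI.1.5]{Kol}. So $\gamma$ lies on a rational curve contracted by $a$. As $(a,b)$ is finite, $b$ does not contract this curve.
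\end{proof}

\subsection{Divisors on abelian varieties}

We call a translate of an abelian subvariety a \emph{coset}.

\begin{lemma}\label{numerical}
Let $V$ be a prime divisor on an abelian variety of dimension $n\geq2$ over an algebraically closed field, and let $H$ be ample. Then $V$ is a coset if and only if $V^2\cdot H^{n-2}=0$.
\end{lemma}

\begin{proof}
A coset is disjoint from one of its translates. Conversely, if $V^2\cdot H^{n-2}=0$ then any translate of $V$ which meets $V$ equals $V$. So $V-v$ is the stabiliser of $V$ for each $v\in V$.
\end{proof}

The next lemma is the theorem of \cite{BT05b,Poo}, whose method goes back to \cite{AI}. We include the proof because we need the congruence on $m$.

\begin{lemma}\label{multiples}
Let $A$ be an abelian variety over $k$, and let $V\subset A$ be a prime divisor which is not a coset. For every $x\in A$ and $d\geq1$ there are $z\in V$ and a positive integer $m\equiv1\pmod d$ with $mz=x$.
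\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of primes dividing $d\ord(x)$. It is enough to find $z\in V$ such that $\ord(z-x)$ is prime to $\Sigma$, for then we can take $m\equiv1$ modulo $d\ord(x)$ and $m\equiv0$ modulo $\ord(z-x)$.

Let $C$ be the normalisation of an irreducible curve cut out on $V$ by ample divisors. A quotient map of $A$ which contracts this curve contracts $V$, and so is zero. Therefore $C\to A$ has the form $\alpha\circ\iota+a$, where $\iota\colon C\to J$ is an Abel--Jacobi embedding and $\alpha\colon J\to A$ is a surjective homomorphism. After translating $\iota$ we may assume that $a=x$. We must find $c\in C$ such that the order of $\iota(c)$ is prime to $\Sigma$.

Define $\iota$ over a finite field $\mathbb F$, with Frobenius $F$. The pullback of the isogeny $F-1$ along $\iota$ is a geometrically connected curve, since $\pi_1(C)\to\pi_1(J)$ is surjective. By Weil's bound, for every large prime $N$ this curve has a point over the extension $\mathbb F'$ of degree $N$. This gives $c\in C(\mathbb F')$ such that $w=\iota(c)$ lies in $(F-1)J(\mathbb F')$, and so
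\[
w+Fw+\dots+F^{N-1}w=0.
\]
Take $N>\ell^{2\dim J}$ for all $\ell\in\Sigma$. If $P\in J(\mathbb F')$ and $\ell P\in J(\mathbb F)$ with $\ell\in\Sigma$, then the Frobenius orbit of $P$ lies in $P+J[\ell]$. Its length is less than $N$ and divides $N$, so $P\in J(\mathbb F)$. By induction on its order, the $\Sigma$-primary part $w_\Sigma$ of $w$ is fixed by $F$. The displayed equation gives $Nw_\Sigma=0$, and hence $w_\Sigma=0$.
\end{proof}

\subsection{Hyperk\"ahler manifolds}

Let $Y$ be a complex projective hyperk\"ahler manifold of known type and dimension $2n\geq4$, with symplectic form $\sigma$. We write $q(x)=q(x,x)$. The form $q$ has signature $(1,\rho-1)$ on $\NS(Y)$, and a non-zero effective divisor pairs positively with an ample class \cite{Huy99}. If $f,f'\in\NS(Y)_\bR$ are isotropic and $q(f,f')>0$, their orthogonal complement is negative definite. Hence
\begin{equation}\label{index}
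q(r)\leq\frac{2\,q(r,f)\,q(r,f')}{q(f,f')}\qquad\text{for all }r\in\NS(Y)_\bR.
\end{equation}

\begin{theorem}[{\cite{AV15,AV17}}]\label{walls}
There is a constant $\kappa$, depending only on the deformation type, with the following property. The ample cone of $Y$ is a connected component of the complement, in the positive cone, of a union of hyperplanes $r^\perp$ with $r\in\NS(Y)$ and $-\kappa\leq q(r)<0$.
\end{theorem}

\begin{theorem}[{\cite{Mar14,Mat17,Wie,MR,MO}}]\label{syz}
A primitive nef isotropic class on $Y$ is the class of $\pi^*\mathcal O(1)$ for a Lagrangian fibration $\pi\colon Y\to\bP^n$. For any primitive isotropic $f\in\NS(Y)$ there is a hyperk\"ahler manifold $Y^+$ birational to $Y$ and an isometry $\NS(Y)\cong\NS(Y^+)$ taking $f$ or $-f$ to a nef class.
\end{theorem}

\subsection{Lagrangian fibrations}

Let $\pi\colon Y\to\bP^n$ be a Lagrangian fibration and $f$ the class of $\pi^*\mathcal O(1)$, which is primitive by Theorem \ref{syz}. Let $\Delta$ be the set of critical values and $K=\bC(\bP^n)$. Over $\bP^n\setminus\Delta$ the fibration is a torsor under an abelian scheme $\cA$. A prime divisor is \emph{horizontal} if it dominates $\bP^n$, and \emph{vertical} otherwise.

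\begin{theorem}\label{fibrations}
In this situation the following hold.
\begin{enumerate}
\item \textup{\cite{Mat00}} The morphism $\pi$ is flat.
\item\label{rankone} \textup{\cite{Voi,Mat16}} Restriction of $H^2(Y,\bQ)$ to a smooth fibre has kernel $f^\perp$.
\item\label{ho} \textup{\cite{HO}} $\Delta$ is a hypersurface. The fibre over a general point of a component of $\Delta$ is either a multiple of a smooth variety, or has only uniruled components.
\end{enumerate}
\end{theorem}

By (\ref{rankone}), a horizontal divisor is ample on the geometric generic fibre. It follows that $\cA_K$ is simple over $K$: otherwise we could pull back a divisor from a proper quotient of the generic fibre.

\begin{lemma}\label{vertical}
The set $\Delta$ is non-empty. The uniruled vertical prime divisors are exactly the irreducible components of $\pi^{-1}(\Delta)$.
\end{lemma}

\begin{proof}
If $\Delta$ were empty, then $\pi_2(\bP^n)=\bZ$ would surject onto the fundamental group $\bZ^{2n}$ of a fibre, because $Y$ is simply connected.

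By flatness, each component of $\pi^{-1}(\Delta)$ is a divisor dominating a component $\Delta_0$ of $\Delta$. To see that it is uniruled, we must exclude that $\pi^*\Delta_0=mD$ with $m>1$. In that case $m$ divides $\deg\Delta_0$, since $f$ is primitive. An affine equation $u\in K$ of $\Delta_0$ then has divisor on $Y$ divisible by $m$. As $\Pic(Y)$ is torsion free, $u$ is an $m$th power in $\bC(Y)$. But $K$ is algebraically closed in $\bC(Y)$, so $u$ is an $m$th power in $K$, which is absurd.

Conversely, let $D$ be a vertical prime divisor dominated by $\bP^1\times W$, with $\dim W=2n-2$. The pullback of $\sigma$ comes from $W$, so the rational curves are tangent to the kernel of $\sigma|_D$. At a general point this kernel is a line tangent to the fibre of $\pi$, because the fibres are Lagrangian. So the curves lie in fibres, and these fibres must be singular.
\end{proof}

\section{Abelian fibrations over finite fields}\label{sec:criterion}

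\begin{proposition}\label{criterion}
Let $X$ be a projective variety of dimension $2n$ over $k$, with a finite morphism $(\pi_1,\pi_2)\colon X\to\bP^n\times\bP^n$. Suppose that there are dense open subsets $U_i\subset\bP^n$, with preimages $X_i=\pi_i^{-1}(U_i)$, such that:
\begin{enumerate}
\item\label{c:torsor} each $X_i\to U_i$ is a torsor under an abelian scheme,
\item\label{c:boundary} every point outside $X_1\cap X_2$ lies on a rational curve, and
\item\label{c:divisor} for some $i$, the general fibre of $\pi_i$ contains a prime divisor which is not a coset, and each of whose points lies on a rational curve in $X$.
\end{enumerate}
Then $X$ has property \textup{(R)}.
\end{proposition}

\begin{proof}
Let $Z\subset X(k)$ be the set of points which lie on no rational curve. By (\ref{c:boundary}) we have $Z\subset X_1\cap X_2$.

\textbf{Step 1:} Multiplication maps.

Fix $i$, let $\cA$ be the abelian scheme in (\ref{c:torsor}), and let $d$ be the order of the generic fibre as a torsor. There is a morphism $\delta$ from the generic fibre to that of $\cA$ with $\delta(z+a)=\delta(z)+da$. It extends to $X_i\to\cA$ because $X_i$ is smooth \cite[8.4, Corollary 6]{BLR}. For $m=1+jd\geq1$ define
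\[
\varphi_m\colon X_i\to X_i,\qquad \varphi_m(z)=z+j\delta(z).
\]
On a fibre with origin chosen in $\delta^{-1}(0)$, this is multiplication by $m$. Thus $\varphi_m$ is finite, and takes rational curves meeting $X_i$ to rational curves. Hence $\varphi_m^{-1}(Z)\subset Z$.

\textbf{Step 2:} $Z$ is not Zariski dense.

Let $A$ be a fibre containing a divisor $V$ as in (\ref{c:divisor}). By Lemma \ref{multiples}, every $x\in A$ is $\varphi_m(z)$ for some $m$ and some $z\in V$. As $z\notin Z$, we get $x\notin Z$.

\textbf{Step 3:} If a fibre $A$ of $\pi_1$ or $\pi_2$ meets $Z$, then $Z\cap A$ is dense in $A$.

Let $x\in Z\cap A$, and choose a prime $\ell\equiv1\pmod{pd\ord(x)}$. Then $Z$ contains $\varphi_{\ell^j}^{-1}(x)=x+A[\ell^j]$ for all $j$.

\textbf{Step 4:} $Z$ is empty.

Otherwise, let $A$ be a fibre of $\pi_1$ meeting $Z$. The map $\pi_2\colon A\to\bP^n$ is finite, hence surjective, so $\pi_2(Z)$ is dense in $\bP^n$ by Step 3. Applying Step 3 to $\pi_2$, we find that $Z$ is dense in $X$. This contradicts Step 2.
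\end{proof}

\section{Twists of a Lagrangian fibration}\label{sec:twists}

Until Section \ref{sec:reduction} we work over $\bC$.

\subsection{Notational conventions}

\begin{itemize}
\item $Y$ is a projective hyperk\"ahler manifold of known type and dimension $2n\geq 4$, with a Lagrangian fibration $\pi$. The symbols $f$, $K$ and $\cA$ are as above.
\item $T$ is the orthogonal complement of $\NS(Y)$ in $H^2(Y,\bZ)$. It is non-degenerate of rank at least two, and $q(\sigma,\cdot)$ is injective on $T_\bQ$.
\item $M=f^\perp\cap\NS(Y)$. The lattice $M/\bZ f$ is negative definite.
\item $e$ is the positive generator of $q(\NS(Y),f)$, and $h\in\NS(Y)$ satisfies $q(h,f)=e$. So $\NS(Y)=\bZ h\oplus M$.
\end{itemize}

\subsection{Construction}

Represent the hyperplane class of $\bP^n$ by a cocycle of closed holomorphic one-forms on an open cover $\{W_i\}$. Their pullbacks correspond under $\sigma$ to commuting vertical vector fields $v_{ij}$, whose flows act on the smooth fibres by translations. For $t\in\bC$, regluing the sets $\pi^{-1}(W_i)$ by $\exp(tv_{ij})$ gives a fibration $Y_t\to\bP^n$ with the same fibres as $\pi$. These form a smooth family over $\bC$, which identifies $H^2(Y_t,\bZ)$ with $H^2(Y,\bZ)$.

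\begin{theorem}\label{periods}
After rescaling $t$, the manifold $Y_t$ has a symplectic form of class $\sigma+tf$ \textup{\cite{AR}}. Every $Y_t$ is K\"ahler \textup{\cite{SV,Aba}}.
\end{theorem}

Let $P=\{q(\sigma,\gamma):\gamma\in T_\bQ\}$. If $t=q(\sigma,\gamma)\in P$, then $h-e\gamma+sf$ is of type $(1,1)$ on $Y_t$, and has positive square for large $s\in\bZ$. So $Y_t$ is projective by Huybrechts' criterion \cite{Huy99}.

\begin{lemma}\label{additive}
For $t\in P$, the generic fibre of $Y_t$ is a torsor under $\cA_K$. If $\xi_t\in H^1(K,\cA_K)$ is its class, then $t\mapsto\xi_t-\xi_0$ is additive.
\end{lemma}

\begin{proof}
The operation $\mu(x,y,z)=x-y+z$ on smooth fibres is a rational map from the main component of $Y\times_{\bP^n}Y\times_{\bP^n}Y$ to $Y$. For $v=v_{ij}$ we have
\[
\mu\bigl(\exp(sv)x,\ \exp(tv)y,\ \exp(uv)z\bigr)=\exp((s-t+u)v)\,\mu(x,y,z).
\]
So $\mu$ glues to a meromorphic map from the main component of $Y_s\times_{\bP^n}Y_t\times_{\bP^n}Y_u$ to $Y_{s-t+u}$, which is holomorphic away from $\Delta$. For $s,t,u\in P$ it is algebraic by Chow's theorem. The triple $(s,0,0)$ gives the torsor structure on the generic fibre of $Y_s$. The triple $(s,0,u)$ gives $\xi_{s+u}=\xi_s-\xi_0+\xi_u$.
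\end{proof}

\begin{proposition}\label{lattice}
Let $\lambda\in M$. For infinitely many primes $\ell$ there is $t\in P$ such that $Y_t$ has a dominant rational map to $Y$, and $\NS(Y_t)=\bZ g\oplus M$ with
\[
q(g,f)=\ell e,\qquad q(g)\equiv0\pmod\ell,\qquad q(g,\mu)\equiv q(\lambda,\mu)\pmod\ell\quad(\mu\in M).
\]
In particular
\[
f'=2eg-\frac{q(g)}{\ell}f
\]
is an isotropic class in $\NS(Y_t)$ with $q(f,f')=2e^2\ell$.
\end{proposition}

\begin{proof}
The group $H^1(K,\cA_K)$ is torsion. By Lemma \ref{additive}, there is a subgroup $T_0\subset T$ of finite index such that $\xi_{q(\sigma,\gamma)}=\xi_0$ for $\gamma\in T_0$.

Let $\ell$ be an odd prime which divides none of $e$, $\ord(\xi_0)$, $[T:T_0]$ and the index of $\NS(Y)\oplus T$ in $H^2(Y,\bZ)$. We also ask that $T/\ell T$ contain a hyperbolic plane. This holds for infinitely many $\ell$: it is enough that minus the determinant of a fixed non-degenerate rank two sublattice be a non-zero square modulo $\ell$. A hyperbolic plane takes every value at a non-zero vector, so we can choose
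\[
\gamma\in T_0\setminus\ell T\qquad\text{with}\qquad e^2q(\gamma)+q(\lambda)\equiv0\pmod\ell.
\]
Put $t=q(\sigma,\gamma)/\ell$. Then $\ell(\xi_t-\xi_0)=0$. If $m>0$ is divisible by $\ell$ and congruent to $1$ modulo $\ord(\xi_0)$, then $m\xi_t=\xi_0$. This gives a finite surjection between the generic fibres, and so a dominant map $Y_t\dashrightarrow Y$.

Write an integral class as $u+\tau$ with $u\in\NS(Y)_\bQ$ and $\tau\in T_\bQ$. It is orthogonal to $\sigma+tf$ if and only if
\[
\tau=-\frac{q(u,f)}{\ell}\,\gamma.
\]
Here $q(u,f)=q(u+\tau,f)$ is an integer, and the denominator of $\tau$ is prime to $\ell$. So this equation forces $\ell\mid q(u,f)$, and then $\tau$ and $u$ are integral. Thus $\NS(Y_t)=\bZ(\ell h-e\gamma)\oplus M$. The class $g=\ell h-e\gamma+\lambda$ has the stated properties.
\end{proof}

\section{The second fibration}\label{sec:second}

We call $r\in\NS(Y)$ \emph{short} if $-\kappa\leq q(r)<0$, with $\kappa$ as in Theorem \ref{walls}. An isotropic class is \emph{wall-free} if it is orthogonal to no short class. A fibration is wall-free if its class $f$ is. This is automatic when $\rho=2$, and is preserved by the twists of Proposition \ref{lattice}, which do not change $M$.

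\begin{lemma}\label{ample}
Suppose that $\pi$ is wall-free.
\begin{enumerate}
\item\label{a:ample} If $x\in\NS(Y)_\bR$ and $q(x,f)>0$, then $x+sf$ is ample for $s\gg0$.
\item\label{a:section} If $\rho(Y)\geq3$, then $\cA(K)$ has an element of infinite order.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{a:ample}) Let $H$ be ample, and let $y$ lie on the segment from $H$ to $x$. Then $q(y,f)>0$, and
\[
y+sf=y_0+s_yf,\qquad\text{where}\quad q(y_0)=0,\quad s_y=s+\frac{q(y)}{2q(y,f)}.
\]
Choose $s>0$ so large that $2s_y>\kappa\,q(y,f)$ along the whole segment. Then $y+sf$ lies in the positive cone. Suppose that it is orthogonal to a short class $r$. As $q(r,f)$ is a non-zero integer, \eqref{index} gives
\[
q(r)\leq-\frac{2s_y\,q(r,f)^2}{q(y,f)}<-\kappa,
\]
a contradiction. Since $H+sf$ is ample, so is $x+sf$ by Theorem \ref{walls}.

(\ref{a:section}) Let $D$ be a vertical prime divisor. Then $q(D,f)=0$. For each $j$ the class $H+jD+sf$ is ample for large $s$, so $q(D,H)+jq(D)>0$. Hence $q(D)\geq0$, and the class of $D$ is proportional to $f$.

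Now take $\lambda\in M$ not proportional to $f$. By Theorem \ref{fibrations}(\ref{rankone}) it defines a $K$-point of the dual of $\cA_K$. This point is not torsion, because no non-zero multiple of $\lambda$ is a combination of vertical divisors. Its image under an isogeny to $\cA_K$ has infinite order.
\end{proof}

\begin{proposition}\label{wallfree}
$Y$ is rationally dominated by a projective hyperk\"ahler manifold of the same deformation type and Picard number which has a wall-free Lagrangian fibration.
\end{proposition}

\begin{proof}
Modulo $f$, there are finitely many $\mu\in M$ with $-4e^2\kappa\leq q(\mu)<0$. Choose $\lambda\in M$ orthogonal to none of them. Apply Proposition \ref{lattice} with $\ell$ greater than all the numbers $|q(\lambda,\mu)|$.

We claim that $f'$ is wall-free. Suppose that $r=ag+\nu$, with $a\in\bZ$ and $\nu\in M$, is short and orthogonal to $f'$. Then $\mu=2er-af'$ lies in $M$, and $q(\mu)=4e^2q(r)$. Furthermore
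\[
0=q(\mu,f')=2e\,q(\mu,g),
\]
so $\ell$ divides $q(\lambda,\mu)$. This contradicts the choice of $\lambda$ and $\ell$. We conclude by applying Theorem \ref{syz} to the primitive class on the ray of $f'$.
\end{proof}

\begin{proposition}\label{two}
Suppose that $\pi$ is wall-free. Then there is a projective twist $\pi_1\colon Y_t\to\bP^n$ which rationally dominates $Y$, is wall-free, has the same Picard number as $Y$, and has a Lagrangian fibration $\pi_2$ with $(\pi_1,\pi_2)$ finite.
\end{proposition}

\begin{proof}
Apply Proposition \ref{lattice} with $\lambda=0$ and $\ell>e^2\kappa$. Both $f$ and $f'$ pair with all of $\NS(Y_t)$ in multiples of $\ell$.

Suppose that a short class $r$ is orthogonal to $f'+sf$ for some $s>0$. Then $q(r,f)$ and $q(r,f')$ are non-zero and have opposite signs. So \eqref{index} gives
\[
q(r)\leq-\frac{2\ell^2}{2e^2\ell}<-\kappa,
\]
which is impossible. By Lemma \ref{ample}, $f'+sf$ is ample for large $s$. By Theorem \ref{walls} it is therefore ample for all $s>0$. So $f'$ is nef, and defines a Lagrangian fibration $\pi_2$ by Theorem \ref{syz}. As $f+f'$ is ample, no curve is contracted by both fibrations.
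\end{proof}

\section{Uniruled divisors}\label{sec:divisors}

A horizontal prime divisor is \emph{of coset type} for a fibration if its intersection with the geometric generic fibre is a union of cosets.

\subsection{Picard number at least three}

\begin{proposition}\label{noncoset}
Let $\pi_1,\pi_2\colon Y\to\bP^n$ be Lagrangian fibrations with $(\pi_1,\pi_2)$ finite. Suppose that the abelian scheme of $\pi_1$ has a rational section $s$ of infinite order. Then for some $i$ there is a uniruled prime divisor which is horizontal, and not of coset type, for $\pi_i$.
\end{proposition}

\begin{proof}
Let $K_1,K_2\subset\bC(Y)$ be the function fields of the two bases. By finiteness, no prime divisor is vertical for both fibrations. We will also use that $Y$ is smooth and simply connected, so that every non-trivial finite cover by a normal variety is branched along a divisor.

Choose a finite Galois extension $K_2'/K_2$, with group $G$, over which all abelian subvarieties of the geometric generic fibre of the abelian scheme of $\pi_2$ are defined. Let $\widetilde Y\to Y$ be the normalisation in the field $\bC(Y)\otimes_{K_2}K_2'$. This is a $G$-cover. Its branch divisors are vertical for $\pi_2$, and hence horizontal for $\pi_1$.

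\textbf{Step 1:} If $D$ is horizontal for $\pi_2$ and its preimage in $\widetilde Y$ is irreducible, then $D$ is not of coset type for $\pi_2$.

The group $\Gal(\overline{K}_2/K_2')$ permutes transitively the components of $D$ in the geometric generic fibre. If they were cosets, they would all be translates of a single abelian subvariety. As $n\geq2$, their sum would not be ample. This contradicts Theorem \ref{fibrations}(\ref{rankone}).

\textbf{Step 2:} The geometric generic fibre $\widetilde A$ of $\widetilde Y\to Y\xrightarrow{\pi_1}\bP^n$ is irreducible.

Let $K_1'$ be the algebraic closure of $K_1$ in $\bC(\widetilde Y)$. The intermediate cover of $Y$ with function field $\bC(Y)\otimes_{K_1}K_1'$ can be branched only along divisors which are vertical for both fibrations. So it is trivial, and $K_1'=K_1$.

\textbf{Step 3:} Let $A$ be the geometric generic fibre of $\pi_1$, and let $\varepsilon\colon A\to E$ be a surjection onto an elliptic curve, with connected fibres. Then all but finitely many fibres of $\varepsilon$ have irreducible preimage in $\widetilde A$.

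Let $\widetilde A\to E'\to E$ be the Stein factorisation. The group $G$ acts on $E'$ with quotient $E$. Let $G_0$ be the kernel of this action. Then $\widetilde A/G_0=A\times_EE'$, so every branch divisor of $\widetilde A/G_0\to A$ is a fibre of $\varepsilon$.

If $G_0\neq G$, then $\widetilde Y/G_0\to Y$ has a branch divisor. It is horizontal for $\pi_1$, and meets $A$ in a union of fibres of $\varepsilon$. Such a union is not ample, which is again a contradiction. So $G_0=G$ and $E'=E$. Since $\widetilde A$ is normal and irreducible, the general fibre of $\widetilde A\to E$ is irreducible.

\textbf{Step 4:} Conclusion.

By Lemma \ref{vertical} there is a uniruled prime divisor $D_0$ which is vertical for $\pi_2$, and so horizontal for $\pi_1$. We may assume that it is of coset type for $\pi_1$. Then a component $V$ of $D_0|_A$ is a fibre of some $\varepsilon\colon A\to E$ as in Step 3.

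Translation by $s$ is a birational automorphism of $Y$. Let $D_j$ be the image of $D_0$ under its $j$th power. This is a uniruled prime divisor, and $V+js$ is a component of $D_j|_A$. The abelian variety of $\pi_1$ is simple over $K_1$, so $\bZ s$ is Zariski dense in it. Hence the fibres $V+js$ of $\varepsilon$ are distinct, and each divisor occurs only finitely often among the $D_j$.

By Lemma \ref{vertical}, $D_j$ is horizontal for $\pi_2$ when $j$ is large. By Step 3, the preimage of $V+js$ in $\widetilde A$ is irreducible when $j$ is large. The generic point of $V+js$ maps to that of $D_j$, so the preimage of $D_j$ in $\widetilde Y$ is also irreducible. By Step 1, $D_j$ is not of coset type for $\pi_2$.
\end{proof}

\subsection{Picard number two}

\begin{lemma}\label{simple}
Let $Y$ be admissible with $\rho(Y)=2$. Then $Y$ is birational to a hyperk\"ahler manifold with a Lagrangian fibration whose geometric generic fibre is simple.
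\end{lemma}

\begin{proof}
By definition $Y$ is of $K3^{[n]}$ type. A primitive isotropic class in $\NS(Y)$ identifies the Mukai lattice of $Y$ with that of a twisted projective K3 surface $S$, in such a way that the class becomes $(0,0,1)$. By the Torelli theorem, $Y$ is birational to a moduli space of twisted sheaves on $S$, whose Mukai vector is orthogonal to $(0,0,1)$; see \cite[Proposition 4.1 and its proof]{Huy17} and \cite{Mar14}. So the sheaves have rank zero. Their supports define a Lagrangian fibration over a linear system $|L|$, whose general fibres are the Jacobians of the members. Also $\rho(S)=\rho(Y)-1=1$.

By \cite{SD}, either $L$ is very ample, or $S$ is a double plane and $|L|$ consists of the preimages of lines or of conics. In each case the singular members of a general pencil are nodal. So the monodromy group is generated by unipotent elements. It acts on the N\'eron--Severi group of the geometric generic fibre through a finite quotient, and therefore trivially. By Theorem \ref{fibrations}(\ref{rankone}) this fibre has Picard number one, so it is simple.
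\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
Suppose that $\rho(Y)\geq3$. By Theorem \ref{syz} and Proposition \ref{wallfree} we may assume that $Y$ has a wall-free fibration. Let $Y'$ be given by Proposition \ref{two}, so that (\ref{cover:finite}) holds. Then (\ref{cover:divisor}) follows from Lemma \ref{ample}(\ref{a:section}) and Proposition \ref{noncoset}.

If $\rho(Y)=2$, apply Proposition \ref{two} to the fibration of Lemma \ref{simple}. The geometric generic fibre of $\pi_1$ is simple of dimension at least two, so none of its prime divisors is a coset. Any uniruled divisor which is vertical for $\pi_2$ then satisfies (\ref{cover:divisor}), and one exists by Lemma \ref{vertical}.
\end{proof}

\begin{remark}
The last paragraph applies to every known type. So Theorems \ref{main} and \ref{cover} remain true if we also admit manifolds of known type with $\rho=2$ and a Lagrangian fibration whose geometric generic fibre is simple.
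\end{remark}

\section{Reduction to finite fields}\label{sec:reduction}

\begin{proposition}\label{spread}
Let $R\subset\bC$ be a finitely generated ring, and let $\mathcal Y$ be a smooth projective $R$-scheme with $Y=\mathcal Y_\bC$ admissible. Then there is a dense open subset of $\Spec R$ such that the fibre over each of its $\Fbar$-points, for every $p$, has property \textup{(R)}.
\end{proposition}

\begin{proof}
We may replace $R$ by a larger finitely generated subring of $\bC$. Indeed, by Chevalley's theorem and the Nullstellensatz, all $\Fbar$-points of a dense open subset of $\Spec R$ lift to the larger ring.

Take $Y'$, $\pi_1$, $\pi_2$ and a uniruled divisor $D$ as in Theorem \ref{cover}. Let $U_i$ be the complement of the critical values of $\pi_i$, and let $H$ be ample on $Y'$. By Theorem \ref{cover}(\ref{cover:divisor}) and Lemma \ref{numerical}, for some $i$ there is a variety $U'$, \'etale over $U_i$, and a relative Cartier divisor $V\subset Y'\times_{\pi_i}U'$ mapping into $D$, whose fibres over $U'$ are geometrically integral and satisfy $V_u^2\cdot H^{n-2}>0$.

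After enlarging $R$, the following finite collection of data is defined over $R$, and retains the stated properties in every geometric fibre:
\begin{itemize}
\item the smooth projective varieties $Y$ and $Y'$, trivialisations of their canonical bundles, and the dominant generically \'etale map $Y'\dashrightarrow Y$;
\item the finite morphism $(\pi_1,\pi_2)$, and the torsor structures over the dense open sets $U_1$ and $U_2$;
\item unirulings of $D$ and of the divisors which make up the complements of the $\pi_i^{-1}(U_i)$, which exist by Lemma \ref{vertical};
\item $H$, $U'$ and $V$.
\end{itemize}
Fix a homomorphism $R\to\Fbar$. By Lemma \ref{numerical}, the fibres of the reduction of $V$ are not cosets. So the reduction of $Y'$ satisfies the hypotheses of Proposition \ref{criterion}, and has property (R). By Lemma \ref{transfer}, so does the reduction of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
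We use Noetherian induction, and may assume that $B$ is integral and affine. If its generic point has positive characteristic, take $p_0$ to be that characteristic. Otherwise embed the coordinate ring of $B$ in $\bC$. Proposition \ref{spread} gives the result over a dense open subset, and the inductive hypothesis gives it over the complement.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}\label{ex:moduli}
Let $S$ be a K3 surface over a number field, of geometric Picard number at least $4$. For $n\geq2$ the Hilbert scheme $S^{[n]}$ has Picard number at least $5$, so Corollary \ref{cor:five} applies to it, whether or not $S$ has an elliptic fibration. The same is true of the other hyperk\"ahler moduli spaces of stable sheaves on $S$ of dimension at least $4$.

At a prime of ordinary reduction for $S$ with $p>n$, the reduction of $S^{[n]}$ is Frobenius split \cite{KT}, and therefore not uniruled \cite{PZ}. At such primes the curves given by Theorem \ref{main} must have unbounded degree.
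\end{example}

The next example is a family whose very general member has Picard number two.

\begin{example}
The variety of lines on a smooth complex cubic fourfold is of $K3^{[2]}$ type, with Pl\"ucker class of square $6$. Its primitive cohomology is isometric to that of the cubic, with the sign of the form changed \cite{BD}. If the cubic contains a plane $\Pi$ and has hyperplane class $\eta$, then $3\Pi-\eta^2$ is primitive of square $24$. The form $6x^2-24y^2$ is isotropic, so the variety of lines is admissible.

Pairs consisting of a smooth cubic fourfold and a plane in it are parametrised by a scheme of finite type over $\bZ$. So there is an absolute constant $p_0$ such that Conjecture \ref{conj} holds for the variety of lines of every smooth cubic fourfold containing a plane over $\Fbar$, whenever $p>p_0$.
\end{example}

Finally we show that divisors of coset type do occur.

\begin{example}\label{ex:cosets}
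An elliptic fibration on a K3 surface $S$ induces a Lagrangian fibration $S^{[2]}\to\bP^2$, with general fibre a product $E\times E'$ of elliptic curves. If $C\subset S$ is a rational multisection, the subschemes meeting $C$ form a uniruled divisor. It meets $E\times E'$ in translates of the two factors, so Lemma \ref{multiples} does not apply. The exceptional divisor of the Hilbert--Chow morphism is vertical for every fibration obtained in this way. Hence no two of these fibrations define a finite morphism, and none of them is wall-free. This is why Proposition \ref{wallfree} is needed before Proposition \ref{two}.
\end{example}

\begin{thebibliography}{99}

\bibitem{Aba} A. Abasheva, \emph{Shafarevich--Tate groups of holomorphic Lagrangian fibrations II}, preprint (2024).

\bibitem{AR} A. Abasheva and V. Rogov, \emph{Shafarevich--Tate groups of holomorphic Lagrangian fibrations}, preprint (2021).

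\bibitem{AV15} E. Amerik and M. Verbitsky, \emph{Rational curves on hyperk\"ahler manifolds}, Int. Math. Res. Not. (2015), 13009--13045.

\bibitem{AV17} E. Amerik and M. Verbitsky, \emph{Morrison--Kawamata cone conjecture for hyperk\"ahler manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017), 973--993.

\bibitem{AI} G. Anderson and R. Indik, \emph{On primes of degree one in function fields}, Proc. Amer. Math. Soc. 94 (1985), 31--32.

\bibitem{BD} A. Beauville and R. Donagi, \emph{La vari\'et\'e des droites d'une hypersurface cubique de dimension $4$}, C. R. Acad. Sci. Paris 301 (1985), 703--706.

\bibitem{BT00} F. Bogomolov and Y. Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. 4 (2000), 351--368.

\bibitem{BT05} F. Bogomolov and Y. Tschinkel, \emph{Rational curves and points on K3 surfaces}, Amer. J. Math. 127 (2005), 825--835; arXiv:math/0310254.

\bibitem{BT05b} F. Bogomolov and Y. Tschinkel, \emph{Curves in abelian varieties over finite fields}, Int. Math. Res. Not. (2005), 233--238.

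\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{CZ} P. Corvaja and U. Zannier, \emph{On the Hilbert property and the fundamental group of algebraic varieties}, Math. Z. 286 (2017), 579--602.

\bibitem{HT} B. Hassett and Y. Tschinkel, \emph{Abelian fibrations and rational points on symmetric products}, Internat. J. Math. 11 (2000), 1163--1176.

\bibitem{Huy99} D. Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999), 63--113; erratum, 152 (2003), 209--212.

\bibitem{Huy17} D. Huybrechts, \emph{The K3 category of a cubic fourfold}, Compos. Math. 153 (2017), 586--620.

\bibitem{HO} J.-M. Hwang and K. Oguiso, \emph{Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration}, Amer. J. Math. 131 (2009), 981--1007.

\bibitem{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

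\bibitem{KT} S. Kumar and J. F. Thomsen, \emph{Frobenius splitting of Hilbert schemes of points on surfaces}, Math. Ann. 319 (2001), 797--808.

\bibitem{Mar14} E. Markman, \emph{Lagrangian fibrations of holomorphic-symplectic varieties of $K3^{[n]}$-type}, in Algebraic and complex geometry, Springer, 2014, 241--283.

\bibitem{Mat00} D. Matsushita, \emph{Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. 7 (2000), 389--391.

\bibitem{Mat16} D. Matsushita, \emph{On deformations of Lagrangian fibrations}, in K3 surfaces and their moduli, Birkh\"auser, 2016, 237--243.

\bibitem{Mat17} D. Matsushita, \emph{On isotropic divisors on irreducible symplectic manifolds}, Adv. Stud. Pure Math. 74 (2017), 291--312.

\bibitem{MO} G. Mongardi and C. Onorati, \emph{Birational geometry of irreducible holomorphic symplectic tenfolds of O'Grady type}, Math. Z. 300 (2022), 3497--3526.

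\bibitem{MR} G. Mongardi and A. Rapagnetta, \emph{Monodromy and birational geometry of O'Grady's sixfolds}, J. Math. Pures Appl. 146 (2021), 31--68.

\bibitem{PZ} Z. Patakfalvi and M. Zdanowicz, \emph{Ordinary varieties with trivial canonical bundle are not uniruled}, Math. Ann. 380 (2021), 1767--1799.

\bibitem{Poo} B. Poonen, \emph{Multiples of subvarieties in algebraic groups over finite fields}, Int. Math. Res. Not. (2005), 1487--1498.

\bibitem{SD} B. Saint-Donat, \emph{Projective models of K-3 surfaces}, Amer. J. Math. 96 (1974), 602--639.

\bibitem{SV} A. Soldatenkov and M. Verbitsky, \emph{Hermitian-symplectic and K\"ahler structures on degenerate twistor deformations}, preprint (2024).

\bibitem{Voi} C. Voisin, \emph{Sur la stabilit\'e des sous-vari\'et\'es lagrangiennes des vari\'et\'es symplectiques holomorphes}, in Complex projective geometry, Cambridge Univ. Press, 1992, 294--303.

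\bibitem{Wie} B. Wieneck, \emph{Monodromy invariants and polarization types of generalized Kummer fibrations}, Math. Z. 290 (2018), 347--378.

\end{thebibliography}

\end{document}
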